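# Birationally superrigid Fano varieties need not be K-semistable

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct a birationally superrigid Fano variety of index one that is K-unstable. This disproves the conjecture of Kim, Okada and Won that birationally rigid Fano varieties are K-stable. It also gives a negative answer to a question of Stibitz and Zhuang on alpha invariants. The conjecture fails for orbifolds too: every positive rational number is the $\delta$-invariant of a birationally superrigid Fano orbifold. Finally, we construct smooth K-unstable Fano varieties of Picard rank one that are not ruled, and hence contain no cylinder.

## 1. Introduction

We work over $\mathbb C$. A $\mathbb Q$-factorial terminal Fano variety $X$ of Picard rank one is *birationally superrigid* if every birational map from $X$ to a Mori fibre space is an isomorphism. Such a variety is birationally rigid. It is not ruled, so it contains no *cylinder*, that is, no nonempty open subset of the form $U\times\mathbb A^1$. *K-unstable* means not K-semistable.

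Following work of Odaka and Okada [OO], Kim, Okada and Won proposed:

**Conjecture 1** ([KOW1, Conjecture 1.9]). A birationally rigid Fano variety is K-stable.

The best previous results are these.

- Stibitz and Zhuang [SZ] proved that a birationally superrigid $X$ with $\alpha(X)\ge\frac12$ is K-stable, and asked whether $\alpha(X)>\frac12$ always holds. They proved $\alpha(X)\ge 1/(\dim X+1)$ when $-K_X$ generates $\operatorname{Cl}(X)$ and $|-K_X|$ is base point free.
- Cheltsov, Sarikyan and Zhuang [CSZ] found superrigid examples with $\frac12\le\alpha\le\frac12+\varepsilon$. They also showed that the equivariant version of the question has a negative answer.
- Conjecture 1 holds for smooth hypersurfaces of index one [Fuj] and for smooth complete intersections of index one and large dimension [Zhu]. It holds for all well-formed quasismooth threefold weighted complete intersections [KOW2, CO, Oka]; the last cases were settled by Okada in 2026.

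Cheltsov, Park, Prokhorov and Zaidenberg made a related prediction.

**Conjecture 2** ([CPPZ, Conjecture 1.32]). A klt Fano variety with no anticanonical polar cylinder is K-polystable.

Kim, Kim and Won [KKW] disproved Conjecture 2 using singular del Pezzo surfaces; see also the survey [DKKW]. Those surfaces are rational and not terminal. They leave open both Conjecture 1 and the smooth case of Conjecture 2. We disprove both.

Let $s_1=2,\ s_2=3,\ s_3=7,\ s_4=43,\dots$ be Sylvester's sequence, defined by $s_{i+1}=s_1\cdots s_i+1$.

**Theorem A.** *Let $n\ge4$. Put $p=s_{n-1}$, $q=s_n$, $d=pq$ and $a_j=(d-1)/s_j$ for $1\le j\le n-2$. The hypersurface*
$$X_n=\Big\{t\Big(t^{d-1}+\sum_{j=1}^{n-2}y_j^{s_j}\Big)+x_1^d+x_2^q+x_3^p=0\Big\}\subset\mathbb P(1,1,p,q,a_1,\dots,a_{n-2}),$$
*with coordinates $t,x_1,x_2,x_3,y_1,\dots,y_{n-2}$, is a $\mathbb Q$-factorial terminal Fano $n$-fold with $\operatorname{Cl}(X_n)=\mathbb Z\cdot K_{X_n}$. It is birationally superrigid, and*
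$$\alpha(X_n)\le\frac{p+q+1}{pq}<\frac1{p-2}\le\frac1{n+1}.$$
*In particular $X_n$ is K-unstable, and $\delta(X_n)$ tends to zero doubly exponentially in $n$.*

The first example is the fourfold
$$t\,(t^{300}+y_1^2+y_2^3)+x_1^{301}+x_2^{43}+x_3^7=0\quad\text{in }\mathbb P(1,1,7,43,150,100).$$
It has $\alpha\le 51/301$ and $\delta\le255/301$.

The varieties $X_n$ are not quasismooth, and [KOW1] emphasizes orbifolds. The conjecture fails for orbifolds as well.

**Theorem B.** *There are birationally superrigid Fano varieties with terminal cyclic quotient singularities as follows.*

1. *There is one of dimension $10$ with $\delta\le 11/21$.*
2. *For every sufficiently large $n$ and every integer $1\le I\le n^2$, there is one of dimension $n$ and Fano index $I$ with $\alpha=1/I$ and $\delta=(n+1)/I$.*

So every positive rational number occurs as $\delta$. Taking $I=n+1$ gives superrigid examples that are K-semistable but not K-stable.

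**Theorem C.** *For every odd $r\ge21$ there is a smooth Fano variety of dimension $r(r+3)/2$ and Picard rank one that is not ruled and has $\delta<8/\sqrt{\pi r}<1$.*

The examples in Theorems A, B and C contain no cylinder for any polarization. We do not settle Conjecture 1 for threefolds or for smooth varieties.

**Method.** Superrigidity concerns only mobile linear systems, while a single very singular divisor can cause instability. In Theorems A and B this divisor is $\{t=0\}$, and it destabilizes through the $\alpha$-invariant, as in [KKW].

The main difficulty is to show that mobile pairs are *canonical* along a positive-dimensional singular locus. We show that they remain log canonical after adding a Cartier boundary through that locus. This replaces Kawamata's lemma [Kwm] on threefold quotient points. Sylvester's sequence is a known source of extremal weighted hypersurfaces [ETW], and our multiplicity estimate is in the spirit of [JK]. Theorem C combines Kollár's characteristic $p$ method with a computation of Hwang, Kim and Park.

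## 2. Preliminaries

We write $A_V(E)$ for the log discrepancy of a prime divisor $E$ over $V$. Let $\mathfrak a_i$ be functions or ideals, and let $c_i\ge0$ be rational. The pair $(V,\prod\mathfrak a_i^{c_i})$ is *lc at $P$* if
$$A_V(E)\ge\sum c_i\operatorname{ord}_E\mathfrak a_i$$
whenever the centre of $E$ contains $P$. A product of lc pairs is lc. We use the following standard facts.

**(M) Multiplicity.** If $V$ is smooth at $P$ and $D$ is an effective $\mathbb Q$-divisor with $\operatorname{mult}_PD\le1$, then $(V,D)$ is canonical, and in particular lc, near $P$ [Ko2, 3.14.1].

**(IA) Inversion of adjunction** [Kwk]. Let $S=\{f=0\}$ be a normal Cartier divisor in a normal Gorenstein variety $V$. Suppose that $\mathfrak a=\prod\mathfrak a_i^{c_i}$ does not vanish along $S$. If $(S,\mathfrak a|_S)$ is lc at $P$, then $(V,f\cdot\mathfrak a)$ is lc at $P$.

Applied to the special fibre of a family, (IA) shows that log canonicity at $P$ may be checked after a $\mathbb G_m$-degeneration fixing $P$. Here the limit variety must be normal and the limit functions nonzero.

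**(K) K-stability.** A klt Fano $n$-fold $X$ is K-semistable if and only if $\delta(X)\ge1$. Moreover $\delta(X)\le(n+1)\alpha(X)$ [FO; BJ, Theorems A and B].

**(C) Cones.** Let $X=\operatorname{Proj}R$ be a weighted hypersurface with affine cone $C=\operatorname{Spec}R$. Suppose that $\operatorname{Sing}C$ has codimension at least $4$, and that $\mathbb G_m$ acts freely outside a subset of codimension at least $2$.

The local ring at the vertex is factorial by [SGA2, XI.3.14], and hence so is the graded ring $R$. Therefore $X$ is $\mathbb Q$-factorial and
$$\operatorname{Cl}(X)=\mathbb Z\cdot\mathcal O(1),\qquad H^0(X,\mathcal O(m))=R_m,\qquad -K_X=\mathcal O(I),$$
where $I$ is the sum of the weights minus the degree. For $\phi\in R_m$ we write $\operatorname{ord}_E\phi$ for the order along $E$ of the $\mathbb Q$-Cartier divisor of $\phi$.

A pair on $X$ given by homogeneous elements is lc at the image of $P\in C\setminus\{0\}$ if and only if the corresponding pair on $C$ is lc at $P$. Indeed, choose a coordinate $\xi$ with $\xi(P)\ne0$ and let $U=C\cap\{\xi=\xi(P)\}$. Then $U\times\mathbb G_m\to C$ is étale. The map $U\to X$ is finite over its open image and étale in codimension one, so [KM, 5.20] applies.

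**Lemma 2.1.** *Let $X$ be as in (C), with $I>0$. Suppose that for every mobile linear system $\mathcal M\subset|\mathcal O(m)|$ with $m>0$, and every exceptional prime divisor $E$ over $X$, a general member $\phi$ of $\mathcal M$ satisfies*
$$A_X(E)-\frac Im\operatorname{ord}_E\phi\ge1.\tag{2.1}$$
*Then $X$ is terminal and birationally superrigid.*

*Proof.* Given $E$, the forms of a sufficiently large and divisible degree vanishing on its centre form a mobile system. So (2.1) gives $A_X(E)>1$, and $X$ is terminal. By (2.1), all the pairs $(X,\frac Im\mathcal M)$ are canonical. This is the Noether–Fano criterion for superrigidity [CS, Theorem 1.26]. ∎

Below, the *order* of a function at $P$ is its $\mathfrak m_P$-adic order. It cannot decrease on restriction to a subscheme through $P$.

**Lemma 2.2.** *Give $w,u_1,\dots,u_l$ positive weights, with $l\ge1$ and $\operatorname{wt}u_i\ge b$. Let $f\in\mathbb C[w,u]$ be monic of degree $e$ in $w$, with weighted degree at most $e\operatorname{wt}w$. Let $\phi$ be a polynomial of weighted degree at most $m$ that vanishes on no component of $S=\{f=0\}$. Then $\phi|_S$ has order at most $em/b$ at every point $P\in S$.*

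*Proof.* Consider multiplication by $\phi$ on the free $\mathbb C[u]$-module $\mathcal O(S)$, with basis $1,w,\dots,w^{e-1}$. The $(i,j)$ entry of its matrix has weighted degree at most $m+(j-i)\operatorname{wt}w$. Its determinant $\Phi$ is therefore a nonzero polynomial of weighted degree at most $em$. The ordinary degree of $\Phi$ is at most $em/b$.

Choose a line $\ell\subset\mathbb A^l$ through the image of $P$ with $\Phi|_\ell\ne0$, and let $G\subset S$ be its inverse image. If $\phi\in\mathfrak m_P^\mu$, then
$$\mu\le\dim\mathcal O_{G,P}/\mathfrak m_P^\mu\le\dim\mathcal O(G)/(\phi)=\deg\Phi|_\ell\le em/b.\qquad∎$$

## 3. Proof of Theorem A

### 3.1. Basic geometry and instability

Write $X=X_n$, and put
$$L=s_1\cdots s_{n-2},\qquad k=p+q,\qquad g=x_1^d+x_2^q+x_3^p.$$
The $s_j$ are pairwise coprime. We have $p=L+1$, $q=Lp+1$ and $\sum_{j\le n-2}1/s_j=1-1/L$. Hence
$$d-1=kL,\qquad k+\sum_j a_j=d-1,\qquad a_j\ge k>q.\tag{3.1}$$
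In particular the weights add up to $d+1$.

The singular locus of the cone $C$ is $\{t=x_1=x_2=x_3=\sum y_j^{s_j}=0\}$, which has codimension $4$. Let
$$Z=\{t=x_1=x_2=x_3=0\}\subset X.$$
It has codimension $3$ in $X$.

The group $\mathbb G_m$ acts freely over $X\setminus Z$. This is clear where $t$ or $x_1$ is nonzero. At the remaining points $x_2^q+x_3^p=0$, so both $x_2$ and $x_3$ are nonzero, and their weights are coprime.

Thus (C) applies with $I=1$, and $X\setminus Z$ is smooth. Also **$\mathcal O(d-1)$ is Cartier**, since at each point of $Z$ some $y_j^{s_j}$ is nonzero. The divisor $H=\{t=0\}$ is prime, because $g$ is irreducible.

At a general point of the cone over $Z$, the functions $x_i,y_j$ are local coordinates on $C$, and $t$ is a unit times $g$. The log canonical threshold of $g$ at the origin is
$$\operatorname{lct}(g)=\frac1d+\frac1q+\frac1p=\frac{k+1}{d}.\tag{3.2}$$
Since $H\sim-K_X$, we obtain
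$$\alpha(X)\le\frac{k+1}{kL+1}<\frac1{L-1}\le\frac1{n+1}.$$
The last inequality uses $n\ge4$.

By (K) and Lemma 2.1, it remains to prove (2.1). Fix a mobile system $\mathcal M\subset|\mathcal O(m)|$ and an exceptional divisor $E$. A general $\phi\in\mathcal M$ is not divisible by $t$.

### 3.2. Centres not contained in $Z$

Choose a point $P\notin Z$ in the centre of $E$. By (M), it suffices to show that $\phi$ has order at most $m$ at $P$.

Suppose $t(P)\ne0$. In the chart $t=1$, consider the divisor $S=\{x_1=x_1(P)\}$. Its equation is
$$x_2^q+x_3^p+\sum y_j^{s_j}+\text{const}=0.$$
By mobility, $\phi$ vanishes on no component of $S$. Lemma 2.2 with $w=x_2$ and $e=b=q$ gives the bound.

Suppose $t(P)=0$. On the smooth curve $\Gamma=\{g=0\}\subset\mathbb P(1,p,q)$, the sheaf $\mathcal O_\Gamma(1)$ is a line bundle of degree $d/(pq)=1$. The variety $H\setminus Z$ is a vector bundle over $\Gamma$ with fibre coordinates $y_j$. Write
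$$\phi|_H=\sum_\beta\phi_\beta(x)\,y^\beta,\qquad \phi_\beta\in H^0\Big(\Gamma,\mathcal O_\Gamma\big(m-\textstyle\sum a_j\beta_j\big)\Big).$$
Choose $\beta$ with $\phi_\beta\neq0$ and $|\beta|$ maximal. Then $\partial_y^\beta(\phi|_H)=\beta!\,\phi_\beta$. So the order of $\phi|_H$ at $P$ is at most $|\beta|+m-\sum a_j\beta_j\le m$.

### 3.3. Centres contained in $Z$

Let $P\in C\setminus\{0\}$ lie over a point of the centre of $E$. Put
$$T=\{j:y_j(P)=0\},\qquad J=\{j:y_j(P)\ne0\}\neq\emptyset .$$
For $j\in T$ let $\ell_j=y_j-\lambda_jx_1^{a_j}$, with $\lambda_j\in\mathbb C$ general. Define two monomial ideals, both generated in degree $k$:
$$\mathfrak c=(x_2x_3,\ x_1^px_3,\ x_1^qx_2),\qquad \mathfrak b=\mathfrak c+(t^k).$$

**Proposition 3.1.** *If $\phi\in R_m$ is not divisible by $t$, then $\big(C,\ \phi^{1/m}\cdot\mathfrak b\cdot\prod_{j\in T}\ell_j\big)$ is lc at $P$.*

This implies (2.1). Indeed, let $b$ be any of the four generators of $\mathfrak b$. By (3.1), the form
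$$b\prod_{j\in T}\ell_j\prod_{j\in J}y_j$$
has degree $d-1$. Its divisor is Cartier and contains $Z$, so its order along $E$ is at least $1$. For $j\in J$ we have $\operatorname{ord}_Ey_j=0$. Hence Proposition 3.1 and (C) give
$$A_X(E)-\tfrac1m\operatorname{ord}_E\phi\ \ge\ \operatorname{ord}_E\mathfrak b+\sum_{j\in T}\operatorname{ord}_E\ell_j\ \ge\ 1.$$

*Proof of Proposition 3.1.* Every hypersurface in Steps 1 and 2 has an equation $tG+g=0$, where $G$ does not involve $x_2,x_3$. Its singular locus lies in the codimension two subset $\{x_2=x_3=0\}$, so it is normal.

**Step 1: cutting.** Put $h=\sum_{j\in J}y_j^{s_j}$. The equations $\ell_j=0$, for $j\in T$, cut out
$$C'=\{t(t^{d-1}+cx_1^{d-1}+h)+g=0\},\qquad c=\sum_{j\in T}\lambda_j^{s_j}.$$
As the $\lambda_j$ vary, these sections cover the dense open subset $\{x_1\ne0\}$ of the prime divisor $\{t=0\}\subset C$. So for general $\lambda_j$, the restriction $\phi|_{C'}$ is still not divisible by $t$. By (IA), it suffices to prove that $(C',\phi^{1/m}\mathfrak b)$ is lc at $P$.

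**Step 2: degenerating.** Introduce a second grading by
$$\nu(t)=d,\qquad \nu(x_1)=1,\qquad\nu(x_2)=p,\qquad\nu(x_3)=q,\qquad\nu(y_j)=0.$$
The corresponding $\mathbb G_m$-action fixes $P$ and preserves $\mathfrak b$. It degenerates $C'$ to the irreducible hypersurface
$$C_0=\{th+g=0\}.$$

Represent $\phi|_{C'}$ by a homogeneous polynomial whose degree in $x_3$ is less than $p$. Let $\phi_0$ be its part of lowest $\nu$-weight, and let $e$ be that weight. Then $\phi_0$ is nonzero on $C_0$. Some monomial of $\phi$ does not involve $t$, so
$$e\le m.$$
It suffices to prove that $(C_0,\phi_0^{1/m}\mathfrak b)$ is lc at $P$.

Let $v$ be a divisorial valuation over $C_0$ whose centre contains $P$, and set
$$\Lambda=A_{C_0}(v)-v(\mathfrak b).$$
We must show that $v(\phi_0)\le m\Lambda$.

The projection $C_0\to W=\mathbb A^3_x\times\mathbb A^J_y$ is birational, with $t=-g/h$. The form $dx\wedge dy/h$ generates $\omega_{C_0}$. Therefore
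$$A_{C_0}(v)=A_W(v)-v(h).\tag{3.3}$$
Let $Q=(0,y(P))\in W$ be the image of $P$.

**Step 3: polynomials in $x$ and $y$.** We claim the following.

*Let $\psi(x,y)$ be a polynomial not divisible by $h$. Suppose it is weighted homogeneous in $x$ and in $y$ separately, with both degrees at most $\mu$. Then*
$$v(\psi)\le\mu\Lambda.\tag{3.4}$$

We may assume $\mu>0$. By (3.3) and the inclusion $\mathfrak c\subset\mathfrak b$, it suffices to show that $(W,h\,\psi^{1/\mu}\mathfrak c)$ is lc at $Q$.

If $h(Q)\ne0$, put $B=\mathbb A^J$. If $h(Q)=0$, put $B=\{h=0\}\subset\mathbb A^J$. In the second case $|J|\ge2$, so $h$ is irreducible, and $B$ is smooth at $y(P)$. In both cases $\psi$ is nonzero on $\mathbb A^3\times B$. Using (IA) in the second case, it suffices to treat $(\mathbb A^3\times B,\psi^{1/\mu}\mathfrak c)$.

Degenerate by a general one-parameter subgroup of the torus acting on $x$. This replaces $\psi$ by a single term $x^\beta\chi(y)$ with $\chi|_B\neq0$. The pair is now a product, and we check each factor.

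*The factor $B$.* Suppose that $y^\gamma$ and $y^{\gamma'}$ have the same weighted degree. Then $\sum(\gamma_j-\gamma'_j)/s_j=0$, so $s_j$ divides $\gamma_j-\gamma'_j$ for every $j$. Thus $\chi$ is a monomial times a polynomial of degree at most $\mu/(d-1)$ in the functions $u_j=y_j^{s_j}$.

The monomial is a unit at $y(P)$. The $u_j$ are local analytic coordinates there, and $B$ is linear in them. So $\chi|_B$ has order at most $\mu$, and $(B,\chi^{1/\mu})$ is lc at $y(P)$ by (M).

*The factor $\mathbb A^3$.* For a divisorial valuation $w$ over $\mathbb A^3$, put
$$\rho=\max\{w(x_1),\ w(x_2)/p,\ w(x_3)/q\}.$$
Then $w(x^\beta)\le\mu\rho$. According to which of the three terms attains the maximum, use the generator $x_2x_3$, $x_1^px_3$ or $x_1^qx_2$ of $\mathfrak c$. This gives
$$\rho+w(\mathfrak c)\le w(x_1x_2x_3)\le A_{\mathbb A^3}(w).$$
For example, in the second case $\rho+p\,w(x_1)\le w(x_1)+p\rho=w(x_1x_2)$. So this factor is lc too, and (3.4) follows.

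**Step 4: the function $h$.** We claim that
$$v(h)\le(d-1)\Lambda.\tag{3.5}$$
Put $\theta=v(g)/d$ and $\sigma=\theta-v(t)$. The equation $th=-g$ gives $v(h)=(d-1)\theta+\sigma$.

Applying (3.4) to $\psi=g$ with $\mu=d$ gives $\theta\le\Lambda$. This proves (3.5) when $\sigma\le0$.

Suppose $\sigma>0$. By (3.2), the product pair $(W,h\,g^{(k+1)/d})$ is lc at $Q$. So $A_{C_0}(v)\ge(k+1)\theta$ by (3.3). Since $t^k\in\mathfrak b$, we get
$$\Lambda\ge(k+1)\theta-k(\theta-\sigma)=\theta+k\sigma.$$
This again gives (3.5).

**Step 5: conclusion.** Substitute $t=-g/h$ and write
$$\phi_0=h^i\,\psi(x,y),$$
where $i\in\mathbb Z$ and $\psi$ is a polynomial not divisible by $h$. The exponent of $t$ in each monomial of $\phi_0$ is at most $e/d$, so $i\ge-e/d$. The substitution respects both gradings. Hence $\psi$ is homogeneous of degree $e$ in $x$, and of degree $m-e-i(d-1)$ in $y$.

If $i\le0$, both degrees are at most $m$. Then (3.4) gives $v(\phi_0)\le v(\psi)\le m\Lambda$.

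If $i>0$, both degrees are at most their sum $\mu=m-i(d-1)$. Then (3.4) and (3.5) give
$$v(\phi_0)\le i(d-1)\Lambda+\mu\Lambda=m\Lambda.$$

This proves Proposition 3.1, and with it Theorem A. ∎

## 4. Proof of Theorem B

### 4.1. A family of Fermat hypersurfaces

Let $c_1,\dots,c_s$, with $s\ge3$, be pairwise coprime positive integers. Let $\Pi$ be their product and $c$ their maximum. Let $\gamma\ge2$ be an integer, and put $d=\gamma\Pi$. We use the following variables:

- a variable $t$ of weight $1$;
- for each $i$, a block $\mathbf y_i=(y_{i1},\dots,y_{ir_i})$ of $r_i\ge2$ variables of weight $\Pi/c_i$;
- optionally, a variable $z$ whose weight $a$ is a proper divisor of $d$.

Let $Y$ be the hypersurface
$$t^d+[z^{d/a}]+\sum_{i,l}y_{il}^{\gamma c_i}=0,$$
where the bracketed term is omitted if $z$ is absent. Let $I$ be the sum of the weights minus $d$. Put
$$N=\frac{\Pi}{\gamma c^2}\ \text{ if $z$ is absent},\qquad N=\min\Big\{a,\frac{\Pi}{\gamma c^2}\Big\}\ \text{ otherwise}.$$

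The cone $C$ is smooth away from the origin, so $Y$ has cyclic quotient singularities. At every nonzero point of $C$, either $t$ or some block is nonzero. Hence all stabilizers have order dividing $\Pi$, and $\mathcal O(\Pi)$ is Cartier.

The weights $\Pi/c_i$ have greatest common divisor $1$. So at a point with nontrivial stabilizer, both $t$ and some whole block vanish. Thus (C) applies.

**Lemma 4.1.** *Let $C'=\{[z^{d/a}]+\sum_iF_i=0\}$, where $F_i$ is a nonsingular form of degree $\gamma c_i$ in a nonempty block of variables of weight $\Pi/c_i$. A nonzero homogeneous function $\phi$ of degree $m$ on $C'$ has order at most $m/N$ at every point $P\ne0$.*

*Proof.* Suppose first that $z$ is present. Both $C'$ and $C'\cap\{z=0\}$ are integral and smooth away from the origin. So $z$ has order at most $1\le a/N$ at $P$. Dividing by a power of $z$, we may assume that $z$ does not divide $\phi$.

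Then $\phi$ vanishes on no component of $S=C'\cap\{z=z(P)\}$. When $z(P)\ne0$ this follows from homogeneity, since the $\mathbb G_m$-orbit of each component is dense in $C'$. If $z$ is absent, put $S=C'$.

After a linear change in one block, the equation of $S$ is monic in one variable. Apply Lemma 2.2 with $e\le\gamma c$ and $b=\Pi/c$. ∎

**Proposition 4.2.** *Suppose that $0<I\le N$. Suppose also that there are integers $e_0\in\{0,1\}$ and $1\le e_i<r_i$ with*
$$e_0+\sum_i e_i\Pi/c_i\equiv0\pmod\Pi.$$
*Then $Y$ is terminal and birationally superrigid. If moreover $z$ is absent and $N\ge n+1$, where $n=\dim Y$, then $\alpha(Y)=1/I$ and $\delta(Y)=(n+1)/I$.*

*Proof.* We verify (2.1). Let $P\in C\setminus\{0\}$ lie over a general point of the centre of $E$. Let $\phi$ be a general member of a mobile system of degree $m$.

We first note that $\phi$ has order at most $m/N\le m/I$ at $P$. If $t(P)=0$, restrict to $\{t=0\}$ and use Lemma 4.1. If $t(P)\ne0$, restrict to the slice $t=t(P)$, $z=z(P)$ and use Lemma 2.2 in the same way. When the stabilizer of $P$ is trivial, (2.1) now follows from (M).

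Suppose the stabilizer is nontrivial. Then $t(P)=0$, and $T=\{i:\mathbf y_i(P)=0\}$ is nonempty. The blocks indexed by $T$ vanish on the whole centre of $E$.

For every $i$ choose $e_i$ general linear forms in $\mathbf y_i$. Let $\Theta$ be the product of all these forms and $t^{e_0}$. Its degree is divisible by $\Pi$, so its divisor is Cartier. This divisor contains the centre of $E$, and hence $\operatorname{ord}_E\Theta\ge1$.

The forms from blocks outside $T$ are units at $P$. Cut $C$ successively by $t=0$ and by the forms from the blocks in $T$. All these sections are smooth at $P$, and the last one is a hypersurface $C'$ as in Lemma 4.1. Since $e_i<r_i$, the sections $C'$ sweep out the prime divisor $\{t=0\}$ as the forms vary. So $\phi|_{C'}\ne0$ for a general choice.

By Lemma 4.1 and (M), the pair $(C',\phi^{I/m})$ is lc at $P$. By (IA), so is $(C,\Theta\,\phi^{I/m})$. Therefore
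$$A_Y(E)-\tfrac Im\operatorname{ord}_E\phi\ge\operatorname{ord}_E\Theta\ge1,$$
and Lemma 2.1 applies.

Now suppose that $z$ is absent and $N\ge n+1$. Put $H=\{t=0\}$. Let $D'\sim_{\mathbb Q}H$ be effective, with support not containing $H$. Then $(Y,H+ND')$ is lc. Along $H$ this follows from Lemma 4.1, (M) and (IA). Away from $H$ it follows from Lemma 2.2 in the chart $t=1$.

Any effective $D\sim_{\mathbb Q}H$ can be written as $\lambda H+(1-\lambda)D'$, with $0\le\lambda\le1$ and $D'$ as above. Hence
$$\min\{1/\lambda,N\}\le\operatorname{lct}(Y,D)\le1/\lambda.$$
This gives $\alpha(Y,H)=1$. For divisors of $m$-basis type [FO, BJ], the largest possible $\lambda$ tends, as $m\to\infty$, to
$$\int_0^1(1-\tau)^n\,d\tau=\frac1{n+1}.$$
So $\delta(Y,H)=n+1$. Since $-K_Y\sim IH$, the formulas follow. ∎

### 4.2. Choice of the data

**Part (1).** Take $(c_i)=(2,3,11,23,31)$. Then $\Pi=47058$ and
$$1+\sum\Pi/c_i=1+23529+15686+4278+2046+1518=\Pi.$$
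Take $r_i=2$, $e_0=e_i=1$ and $\gamma=2$, and include $z$ with weight $a=22$. Then $Y$ is the Fermat hypersurface of degree $94116$ in
$$\mathbb P(1,22,1518,1518,2046,2046,4278,4278,15686,15686,23529,23529).$$
It has dimension $10$ and index $I=21$. Since $\Pi/(\gamma c^2)=47058/1922>24$, we have $N=22$.

Proposition 4.2 shows that $Y$ is superrigid. As $-K_Y\sim21\{t=0\}$, we have $\alpha(Y)\le1/21$. By (K), $\delta(Y)\le11/21$.

**Part (2).** Omit $z$. Take $c_1=1$, and let $c_2,\dots,c_s$ be the primes up to $n^{1/3}$. By Chebyshev's estimate, $\Pi$ grows faster than any power of $n$.

For $i\ge2$ choose $r_i$ with
$$c_i<r_i\le2c_i,\qquad r_i\Pi/c_i\equiv I-1\pmod{c_i}.$$
Put $r_1=n+1-\sum_{i\ge2}r_i$, so that $r_1\ge n+1-2n^{2/3}$. The congruences show that
$$\gamma=\frac{1-I+\sum_i r_i\Pi/c_i}{\Pi}$$
is an integer. The resulting hypersurface has dimension $n$ and index $I$.

For large $n$, uniformly in $1\le I\le n^2$, we have $r_1\ge2$, $\ 2\le\gamma\le n+1$ and $N\ge n^2$. Apply Proposition 4.2 with $e_0=0$ and $e_i=c_i$. ∎

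## 5. Proof of Theorem C

Let $\omega$ be an alternating form of rank $2r$ on a vector space $M$ of dimension $2r+1$. Let $V\subset\operatorname{Gr}(r,M)$ be the *odd symplectic Grassmannian* of isotropic $r$-planes, and let $H$ be the Plücker class.

The variety $V$ is defined over $\mathbb Z$ as the zero scheme of a section of $\bigwedge^2\mathcal U^*$, where $\mathcal U$ is the tautological bundle. For an isotropic $U$, the map $M/U\to U^*$ given by $\omega$ has corank at most one. So the derivative $\operatorname{Hom}(U,M/U)\to\bigwedge^2U^*$ of the section is surjective. Thus, in every characteristic, $V$ is smooth, with
$$\dim V=r(r+3)/2,\qquad -K_V=(r+2)H.$$
It is a Schubert variety in the symplectic Grassmannian of a $(2r+2)$-dimensional space, and over $\mathbb C$ it has Picard rank one [Mih].

Hwang, Kim and Park [HKP] computed the greatest Ricci lower bound of $V$. This number equals $\min\{1,\delta(V)\}$ by [BBJ, CRZ]. For $r\ge2$ their result reads
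$$\delta(V)=\frac{2\,(2r+1)!}{(r+2)\,(2^r\,r!)^2}.\tag{5.1}$$

Let $r\ge21$ be odd, and put $a=(r+3)/2$. Let $f:X\to V$ be a double cover branched along a smooth divisor $B\in|2aH|$. Then $X$ is smooth and
$$-K_X=\tfrac{r+1}2\,f^*H.$$
The ramification divisor is ample in $X$ and isomorphic to $B$. The Lefschetz theorem gives $\operatorname{Pic}X\cong\operatorname{Pic}B\cong\operatorname{Pic}V$.

**Every such $X$ is K-unstable.** Let $v$ be a divisorial valuation on $V$, and let $w$ be an extension of $v$ to $X$. Then
$$A_X(w)=A_V(v)-\tfrac12v(B)\le A_V(v),$$
$$\operatorname{vol}(f^*H-\tau w)\ge2\operatorname{vol}(H-\tau v)\quad(\tau\ge0).$$
The valuative formula for $\delta$ [BJ, Theorem C] gives $\delta(X,f^*H)\le\delta(V,H)$. Using (5.1) and $\binom{2r}r4^{-r}\le1/\sqrt{\pi r}$, we obtain
$$\delta(X)\le\frac{2(r+2)}{r+1}\,\delta(V)=\frac{4(2r+1)}{r+1}\binom{2r}{r}4^{-r}<\frac8{\sqrt{\pi r}}<1.$$

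**Some such $X$ is not ruled.** We use the following theorem of Kollár [Ko1, V.5.11]. Let $V_0$ be smooth and projective, of dimension at least $3$, over an algebraically closed field of characteristic $2$. Let $\mathcal L$ be a line bundle such that $\omega_{V_0}\otimes\mathcal L^2$ is ample and $H^0(\mathcal L^2)$ surjects onto $\mathcal L^2/\mathfrak m_P^4\mathcal L^2$ for every closed point $P$. Then the double cover defined by a general section of $\mathcal L^2$ is not separably uniruled, and so is not ruled.

These hypotheses hold for $V_0=V_{\overline{\mathbb F}_2}$ and $\mathcal L=\mathcal O(aH)$. Indeed, $K_V+2aH=H$ is very ample and $2a\ge3$. Choose such a general section.

Since $V_0$ is a Schubert variety, $H^1(V_0,\mathcal O(2aH))=0$ by [MR]. So the section lifts to the ring of Witt vectors of $\overline{\mathbb F}_2$. Let $K$ be the fraction field of this ring. The lifts are Zariski dense in $H^0(V_K,\mathcal O(2aH))$, so we may choose one whose divisor on $V_K$ is smooth.

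The resulting family of double covers has smooth generic fibre and integral, non-ruled special fibre. By Matsusaka's theorem, ruledness specializes in such a family [Ko1, IV.1.6]. Hence the geometric generic fibre is not ruled. An isomorphism $\overline K\cong\mathbb C$ gives the required variety $X$. ∎
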